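\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\m}{\mathbf{m}}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}

\title[Convex core coordinates]{Convex core coordinates on Teichm\"uller spaces: the conjectures of Thurston and Mess}
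\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Thurston conjectured that a convex cocompact hyperbolic $3$-manifold is determined by the metric on the boundary of its convex core. Mess conjectured that a globally hyperbolic anti-de Sitter $3$-manifold is determined by this metric, and, in the non-Fuchsian case, also by its bending laminations. We prove these three conjectures. In particular, the composition of the left earthquakes along two laminations which fill a closed surface has exactly one fixed point in the Teichm\"uller space.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$. We write $\T=\T(S)$ for its Teichm\"uller space, $\Delta$ for the diagonal of $\T\times\T$, and $\ML$ for the space of measured laminations. A pair $(\lambda,\mu)\in\ML\times\ML$ \textit{fills} if $i(\lambda,\kappa)+i(\mu,\kappa)>0$ for every nonzero $\kappa\in\ML$. Let $\Fill$ be the set of filling pairs.

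Harmonic maps and laminations provide parallel systems of coordinates. Around a point of $\T$, one has Wolf's coordinates by Hopf differentials \cite{Wol89} and Thurston's coordinates by earthquakes \cite{Ker83}. The former recover Thurston's lamination boundary at infinity, by Wolf for closed surfaces and by Sakai \cite{Sak22} for punctured surfaces. On the analytic side there are also two-sided versions. Given $h,h'\in\T$, there is a unique conformal structure from which the harmonic maps to $h$ and $h'$ have opposite Hopf differentials \cite{Sch93}, and the two foliations of this differential identify $(\T\times\T)-\Delta$ with $\Fill$ \cite{GM91}. Similarly, a convex cocompact hyperbolic $3$-manifold is parametrized by the metrics on the convex surfaces of constant curvature $K\in(-1,0)$ in its ends \cite{Lab92,Sch06}. The corresponding statements for laminations are conjectures of Thurston and Mess. They are degenerate limits of analytic problems, and uniqueness is not preserved under taking limits.

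We now state them. Let $M$ be a compact connected oriented $3$-manifold with nonempty boundary, other than a ball or a solid torus, whose interior admits a convex cocompact hyperbolic metric. Let $\D$ be the space of isotopy classes of such metrics. The boundary of the convex core of $q\in\D$ is a hyperbolic surface $\m(q)\in\T(\partial M)$ bent along a measured lamination $\beta(q)$. Let $\F\subset\D$ be the \textit{Fuchsian locus}, where the convex core is two-dimensional. Thurston's conjecture is that $\m(q)$ determines $q$. The best known case is $M=S\times[0,1]$, where $\D$ is the quasi-Fuchsian space.

Let $E_{\lambda}\colon\T\to\T$ be the left earthquake along $\lambda\in\ML$. For $(h,h')\in\T\times\T$, define $\lambda_\pm\in\ML$ and $m_\pm\in\T$ by
\begin{equation}\label{eq:Mess}
 h'=E_{2\lambda_+}(h),\quad m_+=E_{\lambda_+}(h),\quad h=E_{2\lambda_-}(h'),\quad m_-=E_{\lambda_-}(h').
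\end{equation}
In his 1990 preprint \cite{Mes07}, Mess identified $\T\times\T$ with the space of maximal globally hyperbolic anti-de Sitter structures on $S\times\R$. Under this identification, $m_\pm$ and $\lambda_\pm$ are the metrics and the bending laminations of the two boundary components of the convex core. He asked whether each of these pairs determines the spacetime.

\begin{maintheorem}\
\begin{enumerate}
\item The map $\m\colon\D\to\T(\partial M)$ is a homeomorphism. On $\D-\F$, it is a $C^1$ diffeomorphism onto its image.
\item The map $(h,h')\mapsto(\lambda_+,\lambda_-)$ is a homeomorphism from $(\T\times\T)-\Delta$ to $\Fill$. In particular, $E_\mu\circ E_\lambda$ has exactly one fixed point for every $(\lambda,\mu)\in\Fill$.
\item The map $(h,h')\mapsto(m_+,m_-)$ is a homeomorphism of $\T\times\T$.
\end{enumerate}
\end{maintheorem}

The content of the theorem is injectivity. Surjectivity follows from work of Sullivan, Epstein--Marden and Labourie in (1) \cite{EM87,Lab92}, and is due to Bonsante--Schlenker in (2) \cite{BS12} and to Diallo in (3) \cite{Dia13}. Bonsante and Schlenker also proved uniqueness in (2) for small multiples of a filling pair, following Bonahon's work on almost Fuchsian groups \cite{Bon05}. A fourth conjecture of this kind, that $\beta(q)$ determines $q\in\D-\F$, was proved by Bonahon--Otal for multicurves \cite{BO04} and by Dular--Schlenker in general \cite{DS24}. The latter proof is topological, and does not give the infinitesimal rigidity needed for (1). To our knowledge, (1), (2) and (3) were open. We do not treat manifolds with cusps.

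Our strategy is to prove infinitesimal rigidity for arbitrary bending laminations, and then to use the known properness of the three maps. In both geometries, the linearized problems for the metric and for the bending lamination are equivalent. In the hyperbolic case this equivalence comes from Bonahon's work \cite{Bon98}.

We first outline the proof of (1), comparing it with the case of multicurves. In that case the double of the convex core is a cone-manifold, and Bonahon and Otal apply the following result, which is proved by using harmonic forms.

\begin{theorem*}[{\cite{HK98}}]
A closed hyperbolic cone $3$-manifold, singular along a link and with cone angles at most $2\pi$, has no nontrivial infinitesimal deformation preserving the cone angles.
\end{theorem*}

This statement does not pass to the limit when the multicurves converge to a lamination. We replace it by an estimate for forms which are only approximately closed: such a form $\omega_0$ can be corrected by an exact form so that $\|\omega_0+ds\|\leq\|d\omega_0\|$ (Theorem \ref{thm:fund}). The estimate rests on the Weitzenb\"ock formula of Matsushima--Murakami \cite{MM63}, as do \cite{HK98} and the $L^2$ theory of Weiss \cite{Wei05}, and we give a short direct proof. The point is that the right-hand side does not see the singular locus. We arrange that $d\omega_0$ is supported in a fixed compact subset of the interior of the convex core, and then we can take the limit.

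Parts (2) and (3) need a different method. In shear coordinates adapted to $\mu$, the earthquake $E_\mu$ is a translation, while $E_\lambda$ is the time-one map of a convex Hamiltonian. This convexity is due to Bestvina--Bromberg--Fujiwara--Souto and Th\'eret \cite{BBFS13,The14}. Thus the derivative of the earthquake flow always turns in the same direction, and we have to show that it never completes a turn. When $\lambda$ is a closed curve, we find a constant Lagrangian subspace which blocks it, by an explicit sum of squares (Proposition \ref{prop:squares}). A limiting argument then shows that $dE_\lambda-\id$ is invertible in general (Theorem \ref{thm:noconj}).

\section{Background}

\subsection{Earthquakes and shear coordinates}\label{sec:shear}

For $\lambda\in\ML$, let $\ell_\lambda$ be its length function and $\{E_{t\lambda}\}_{t\in\R}$ its earthquake flow. We use the following facts from \cite{Ker83,Ker85,Wlp83}. The two maps $(h,\lambda)\mapsto(h,E_{\pm\lambda}(h))$ are homeomorphisms from $\T\times\ML$ to $\T\times\T$. The function $\ell_\lambda$ is real-analytic, and depends continuously on $\lambda$ in the $C^\infty_{\mathrm{loc}}$ topology. The flow $E_{t\lambda}$ is generated by the vector field $X_\lambda$ defined by $\Omega(X_\lambda,\cdot)=d\ell_\lambda$, where $\Omega$ is a fixed multiple of the Weil--Petersson form.

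Let $\nu$ be a maximal geodesic lamination and $\tilde\nu$ its lift to $\HH^2$. Their complementary ideal triangles are called \textit{plaques}. A \textit{transverse cocycle} is a finitely additive signed transverse measure for $\nu$. Transverse cocycles form a vector space $\Hc(\nu)$ of dimension $6g-6$. We write $\alpha(P,Q)$ for the value of $\alpha\in\Hc(\nu)$ on a geodesic segment $k$ from a plaque $P$ to a plaque $Q$ of $\tilde\nu$.

We orient the leaves crossing $k$ so that they point to the left of $k$. For a plaque $R$ meeting $k$, let $g_R^-$ and $g_R^+$ be the sides through which $k$ enters and leaves $R$. The set $k\cap\tilde\nu$ has measure zero, and a leaf depends in a Lipschitz way on its intersection point with $k$. For an oriented geodesic $g$, let $\xi_g$ be the unit infinitesimal translation along $g$.

\begin{prop}[\cite{Bon96,SB01}]\label{prop:shear}
The following hold.
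\begin{enumerate}[(I)]
\item The shear coordinates identify $\T$ real-analytically with an open convex cone in $\Hc(\nu)$. If $\nu$ contains the support of $\mu\in\ML$, then $E_\mu$ is a translation.
\item Let $h\in\T$ have holonomy $\rho$. For $\alpha$ near $0$ in $\Hc(\nu)\otimes\C$, the series $\sum_Re^{|\alpha(P,R)|}\operatorname{length}(k\cap R)$ and the ordered product
\[
\varphi^\alpha_{PQ}=\prod_R\Bigl(e^{\alpha(P,R)\xi_{g_R^-}}\,e^{-\alpha(P,R)\xi_{g_R^+}}\Bigr)\cdot e^{\alpha(P,Q)\xi_{g_Q^-}}
\]
converge uniformly, where $R$ runs over the plaques strictly between $P$ and $Q$. The maps $\varphi^\alpha_{PQ}$ are equivariant and satisfy $\varphi^\alpha_{PQ}\varphi^\alpha_{QR}=\varphi^\alpha_{PR}$. For real $\alpha$, the representation $\rho^\alpha_P(\gamma)=\varphi^\alpha_{P,\gamma P}\,\rho(\gamma)$ is a holonomy of $h+\alpha$.
\item Choose a point $c_P$ in each plaque, and extend the tangent lines of $\nu$ to a continuous line field away from these points. Its orientation cover completes to a branched double cover $\widehat S\to S$. The oriented lift of $\nu$ defines an isomorphism $\alpha\mapsto[\alpha]$ from $\Hc(\nu)$ to the anti-invariant part of $H_1(\widehat S;\R)$, under which $\Omega$ is a constant multiple of the intersection form. If a path from $c_P$ to $c_Q$ crosses each leaf of $\tilde\nu$ at most once, and has a lift $\hat k$ to $\widehat S$ which the oriented leaves always cross from right to left, then $\alpha(P,Q)=\hat k\cdot[\alpha]$.
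\end{enumerate}
\end{prop}

Differentiating the product in (II), we obtain the Killing field
\begin{equation}\label{eq:phidot}
\frac{d}{dt}\Big|_{t=0}\varphi^{t\alpha}_{PQ}=\sum_R\alpha(P,R)\bigl(\xi_{g_R^-}-\xi_{g_R^+}\bigr)+\alpha(P,Q)\,\xi_{g_Q^-}.
\end{equation}
Let $\gamma$ be a closed geodesic which is not a leaf of $\nu$, and let $P$ be a plaque meeting its axis. Let $\theta_R^\pm$ be the angle between the axis and $g_R^\pm$. Pairing \eqref{eq:phidot} with the infinitesimal translation along the axis gives the cosine formula
\begin{equation}\label{eq:cos}
d\ell_\gamma(\alpha)=\sum_R\alpha(P,R)(\cos\theta_R^--\cos\theta_R^+)+\alpha(P,\gamma P)\cos\theta_{\gamma P}^-.
\end{equation}

A transverse cocycle also defines a linear form on the compactly supported H\"older functions on the space of geodesics of $\HH^2$. The right-hand side of \eqref{eq:cos} is the integral of $\cos\theta$ along $\gamma$ against this linear form. Such forms describe the tangent vectors to $\ML$.

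\begin{theorem}[\cite{Bon97}]\label{thm:tangent}
Suppose that $\lambda_n\to\lambda\neq0$ in $\ML$ and $\lambda_n\neq\lambda$. After passing to a subsequence, the supports of $\lambda_n$ converge to a subset of a maximal lamination $\nu$, and there exist positive numbers $\varepsilon_n\to0$ and a nonzero $\alpha\in\Hc(\nu)$ such that
\[
\frac{\lambda_n(\phi)-\lambda(\phi)}{\varepsilon_n}\to\alpha(\phi)
\]
for every compactly supported H\"older function $\phi$.
\end{theorem}

Here $\varepsilon_n$ is the distance from $\lambda_n$ to $\lambda$ in a train track chart. Finally, we recall what is known about the maps defined by \eqref{eq:Mess}.

\begin{theorem}\label{thm:AdSproper}\
\begin{enumerate}
\item (\cite{Mes07,BS12}) The pair $(\lambda_+,\lambda_-)$ fills if $h\neq h'$, and the resulting map $(\T\times\T)-\Delta\to\Fill$ is proper.
\item (\cite{Dia13}, see also \cite{BDMS21}) The map $(h,h')\mapsto(m_+,m_-)$ is proper.
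\end{enumerate}
\end{theorem}

\subsection{Convex cores of hyperbolic 3-manifolds}\label{sec:cores}

By the Ahlfors--Bers theory, the conformal boundary identifies $\D$ with $\T(\partial M)$. The tangent space $T_q\D$ is the complex vector space $H^1(M;\E)$, where $\E$ is the flat $\mathfrak{sl}_2(\C)$-bundle of germs of Killing fields. Let $N(q)$ be the convex core.

The pair $(\m(q),\beta(q))$ consists of the Thurston coordinates of the projective structure at infinity, and so it depends continuously on $q$ \cite{KT92,KS95}. When $\m(q)$ stays in a compact set, the length of $\beta(q)$ is bounded \cite{BC05}, and hence the conformal boundary stays in a compact set. Thus $\m$ is proper.

If $q\in\F$, then $M$ is an interval bundle over the totally geodesic surface $N(q)$, and $\m(q)$ is the double of this surface. Each isotopy class of interval bundle structures gives a submanifold of $\D$ of half the dimension, on which $\m$ is smooth and injective. The closed set $\F$ is the union of these countably many submanifolds. They have codimension at least $3$, since $\dim_\R\D\geq6$.

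Let $\Sigma$ be a component of $\partial M$. For $\lambda\in\ML(\Sigma)$ and $h\in\T(\Sigma)$, let $B_\lambda(h)$ be the character of the representation $\pi_1(\Sigma)\to\mathrm{PSL}_2(\C)$ obtained by bending $h$ along $\lambda$. The map $B_\lambda$ extends holomorphically to the quasi-Fuchsian space, and this extension is continuous in $\lambda$ \cite{EM87,Kou98}. Therefore $d_hB_\lambda$ is continuous in $(h,\lambda)$. The holonomy of $q$ on $\Sigma$ is non-elementary and equals $B_{\beta(q)}(\m(q))$, where we restrict $\m(q)$ and $\beta(q)$ to $\Sigma$. We set
\[
L_\Sigma(q)=\operatorname{image}\bigl(d_{\m(q)}B_{\beta(q)}\bigr)\subset H^1(\Sigma;\E).
\]
This is the real subspace of infinitesimal deformations which fix the bending.

Bonahon \cite{Bon98} proved that on $\D-\F$ the map $\m$ is $C^1$ and $\beta$ has a directional derivative $\dot\beta$ along each $v\in T_q\D$. He also proved that $v|_\Sigma=d\m(v)+i\dot\beta$ in the holomorphic shear-bend coordinates of a maximal lamination containing the supports of $\beta(q)$ and $\dot\beta$. In these coordinates $L_\Sigma(q)$ is the subspace of real cocycles. We use his results in the following form.

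\begin{theorem}[\cite{Bon98}]\label{thm:Bonahon}
The map $\m$ is $C^1$ on $\D-\F$. If $v\in T_q\D$ satisfies $d\m(v)=0$, then $(iv)|_\Sigma\in L_\Sigma(q)$ for every component $\Sigma$ of $\partial M$.
\end{theorem}

We say that $q\in\D-\F$ is \textit{rational} if $\beta(q)$ is a weighted multicurve. By \cite{DS24}, the map $\beta\colon\D-\F\to\ML(\partial M)$ is injective, so it is open by invariance of domain. Hence the rational points are dense. This is our only use of \cite{DS24}.

\section{Harmonic deformations of convex cores}

\subsection{The Fundamental Lemma}

Let $q$ be rational, and let $W$ be the double of $N(q)$. It is a closed orientable hyperbolic cone-manifold, singular along the bending locus $K$. Near each component of $K$, the metric is
\[
dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dz^2,\qquad\theta\in\R/\Theta\Z,\quad z\in\R/\ell\Z,
\]
where $0<\Theta<2\pi$. Let $Z=\partial/\partial z$, and let $\mathbf z$ be the parallel section of $\E$ defined by this Killing field. A smooth $\E$-valued $1$-form on $W-K$ is \textit{standard} if it is a constant multiple of $\mathbf z\,dz$ near each component of $K$.

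We recall the metric description of $\E$ from \cite{MM63,HK98}. The value and the curl of a Killing field identify $\E$ with the complexified tangent bundle, which we equip with the real inner product $\langle\cdot,\cdot\rangle$. The flat connection is $d=D+T$, where $D$ is the Levi-Civita connection and $T_ys=i\,y\times s$. The tensor $T$ is parallel and each $T_y$ is symmetric. Let $\delta$ be the formal adjoint of $d$, and $\|\cdot\|$ the $L^2$ norm on $W-K$.

\begin{theorem}\label{thm:fund}
For every standard $1$-form $\omega_0$, there exists a smooth section $s$ of $\E$ over $W-K$ such that
\[
\|\omega_0+ds\|\leq\|d\omega_0\|.
\]
\end{theorem}

\begin{proof}
In an orthonormal frame $\{e_j\}$ we have $\sum_jT_j^2=2$, so $\delta d=D^*D+2$ on sections. Hence $\|ds\|^2=\|Ds\|^2+2\|s\|^2$ for compactly supported $s$. Let $H^1_0$ be the completion for this norm, and let $s\in H_0^1$ minimize $\|\omega_0+ds\|$. Then $s$ is smooth, and $\omega=\omega_0+ds$ is orthogonal to $dH^1_0$. In particular $\delta\omega=0$, while $d\omega=d\omega_0$.

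\medskip
\textit{Step 1: the Weitzenb\"ock formula.} Write $\omega_j=\omega(e_j)$ and $D_j\omega_k=(D_{e_j}\omega)(e_k)$. Since $T$ is symmetric and parallel,
\begin{align*}
\langle D\omega,T\omega\rangle+\langle D^*\omega,T^*\omega\rangle
&=\sum_{j,k}\bigl(\langle D_j\omega_k,T_j\omega_k-T_k\omega_j\rangle-\langle D_j\omega_j,T_k\omega_k\rangle\bigr)\\
&=\tfrac12\dv Y,
\end{align*}
where
\begin{equation}\label{eq:Y}
Y_j=\sum_k\bigl(\langle\omega_k,T_j\omega_k\rangle-2\langle\omega_j,T_k\omega_k\rangle\bigr).
\end{equation}
A real $3\times3$ matrix $A$ satisfies $e_j\times Ae_k-e_k\times Ae_j=((\tr A)I-A^{t})(e_j\times e_k)$ and $|(\tr A)I-A^t|^2=(\tr A)^2+|A|^2$. Applying this to the real and imaginary parts of $\omega$, we find $|T\omega|^2\geq|\omega|^2$. Expanding $|d\omega|^2+|\delta\omega|^2$ now gives
\begin{equation}\label{eq:Weitz}
|d\omega_0|^2\geq|\omega|^2+\dv Y.
\end{equation}
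Let $\Sigma_r$ be the union of the tori at distance $r$ from $K$. It suffices to show that the flux of $Y$ through $\Sigma_r$ tends to $0$ along some sequence $r\to0$. Below, the constants $C$ may depend on $W$ and $\omega_0$, but not on $r$.

We use the frame $e_r,e_\theta,e_z$ in \eqref{eq:Y}. A triple product involving $e_r$ or $e_\theta$ contains the $e_z$-component of one of the other two vectors. The only term of $Y_r$ involving $T_z$ contains $\omega(e_z)$. Hence
\begin{equation}\label{eq:flux}
|Y_r|\leq C|\omega|\,\bigl(|\omega(Z)|+|\omega\cdot Z|\bigr).
\end{equation}
Here the dot denotes the complex bilinear extension of the metric, so that $\omega\cdot Z$ is a scalar $1$-form. Say that a tensor $u$ is \textit{tame} if
\[
\int_{\Sigma_r}|u|^2\leq Cr\log(1/r)\quad\text{for small }r.
\]
If $u$ and $Du$ are $L^2$ near $K$, then $u$ is tame. Indeed, along a radial segment,
\[
|u(r)|\leq|u(r_0)|+\bigl(\log(r_0/r)\bigr)^{1/2}\Bigl(\int_r^{r_0}|Du|^2\,t\,dt\Bigr)^{1/2}.
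\]
In particular $s$ is tame.

\medskip
\textit{Step 2: $\omega(Z)$ is tame.} Near $K$, the flow of $Z$ acts on $\E$ preserving $d$, the metric and $\omega_0$. Let $s_t$ be the pull-back of $s$ by this flow, and set $u=s_t-s$. If $\chi(r)$ is a cutoff function equal to $1$ near $K$, then $du$ is orthogonal to $d(\chi^2u)$. Therefore
\[
\|\chi\,du\|\leq2\|d\chi\otimes u\|\leq C|t|.
\]
Dividing by $t$ and letting $t\to0$, we see that the Lie derivative $\mathcal L_Zs=D_Zs-D_sZ$ has an $L^2$ covariant derivative near $K$. The same holds for $D_Zs$, because the covariant derivatives of $Z$ are bounded. Since $\omega(Z)=D_Zs+O(1+|s|)$, it is tame.

\medskip
\textit{Step 3: $\omega\cdot Z$ is tame.} Set $f=s\cdot Z$. We have $\omega\cdot Z=df+O(1+|s|)$, so we have to show that $df$ is tame. By Step 2, the function $\partial_zf=(\mathcal L_Zs)\cdot Z$ has an $L^2$ derivative, and so it is tame. Since $D^*Ds=-2s-\delta\omega_0$ is $L^2$, so is the Laplacian
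\[
\Delta'f+\tanh r\,\partial_rf+\cosh^{-2}r\,\partial_z^2f
\]
of $f$, where $\Delta'$ is the Laplacian of the slices $\{z=\mathrm{const}\}$. Hence $\Delta'f$ is $L^2$.

Each slice is conformal to the flat cone $d\varrho^2+\varrho^2d\theta^2$, where $\varrho=\tanh(r/2)$, with a factor bounded above and below. After cutting off $f$ and integrating in $z$, it is enough to prove the following. If $\phi$ is smooth away from the tip of this cone and supported in $\{\varrho<1\}$, and if $d\phi$ and the flat Laplacian $G$ of $\phi$ are $L^2$, then
\begin{equation}\label{eq:cone}
\int_{\{\varrho=r\}}|d\phi|^2\leq r\log(1/r)\int|G|^2\qquad(r\leq1/e).
\end{equation}
Let $\phi_a(\varrho)$ and $G_a(\varrho)$ be the coefficients of a normalized Fourier mode $\Theta^{-1/2}e^{\pm ia\theta}$. Since $\Theta<2\pi$, either $a=0$ or $a>1$. The functions $w_\pm=\phi_a'\pm a\phi_a/\varrho$ belong to $L^2(\varrho\,d\varrho)$ and satisfy
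\[
(\varrho^{1\mp a}w_\pm)'=\varrho^{1\mp a}G_a.
\]
We integrate the equation for $w_-$ from $0$; the constant of integration vanishes since $w_-$ is $L^2$. If $a>1$, we integrate the equation for $w_+$ from $1$. This gives
\[
|w_-(r)|\leq\frac1r\int_0^r|G_a|\,\varrho\,d\varrho,\qquad|w_+(r)|\leq\int_r^1|G_a|\,d\varrho.
\]
If $a=0$, then $w_+=w_-$. In all cases $|w_\pm(r)|^2\leq\log(1/r)\int|G_a|^2\varrho\,d\varrho$ by the Cauchy--Schwarz inequality. The left-hand side of \eqref{eq:cone} is the sum of $\frac r2(|w_+|^2+|w_-|^2)$ over the modes, so \eqref{eq:cone} follows.

\medskip
By \eqref{eq:flux} and Steps 2 and 3,
\[
\Bigl(\int_{\Sigma_r}|Y_r|\Bigr)^2\leq Cr\log(1/r)\int_{\Sigma_r}|\omega|^2.
\]
The right-hand side has lower limit $0$, because $\omega$ is $L^2$ and $1/(r\log(1/r))$ is not integrable at $0$. Integrating \eqref{eq:Weitz} completes the proof.
\end{proof}

\subsection{Infinitesimal rigidity}

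Deformations which fix the bending give standard forms.

\begin{lemma}\label{lem:extend}
Let $q$ be rational. Let $U$ be a collar of a component $\Sigma$ of $\partial N(q)$, and $U'\subset W$ its double. For every $w\in L_\Sigma(q)$, there exists a closed standard $1$-form on $U'-K$ which is invariant under the mirror involution and represents $w$ on $U$. Near the inner boundary of $U$, it can be chosen to be any given closed form representing $w$.
\end{lemma}

\begin{proof}
Write $w$ as the derivative of $\rho_t=B_{\beta(q)}(h_t)$. The quotient of $U'-K$ by the involution is an orbifold with mirrors along the faces of $\Sigma$. Its fundamental group is generated by $\pi_1(\Sigma)$ and reflections $r_F$ indexed by the lifts $F$ of the faces, with the relations $r_F^2=1$ and $\gamma r_F\gamma^{-1}=r_{\gamma F}$. We extend $\rho_t$ to this group by sending $r_F$ to the reflection in the plane which contains the face $F$ of the bent surface. The derivative is an invariant class in $H^1(U'-K;\E)$ extending $w$.

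Consider a component of $K$, and conjugate so that its axis does not depend on $t$. The holonomy of the meridian is then constant, since the bending angle is constant. The holonomy of the longitude is a pure translation along the axis, since it preserves the two adjacent faces. Hence, on a tube around this component, our class is represented by a constant multiple of $\mathbf z\,dz$. Adding an exact form and averaging over the involution, we obtain an invariant standard representative. Adding another exact form and its mirror image gives the last assertion.
\end{proof}

\begin{theorem}\label{thm:hyprigid}
Let $q\in\D-\F$ and $v\in T_q\D$. If $v|_\Sigma\in L_\Sigma(q)$ for every component $\Sigma$ of $\partial M$, then $v=0$.
\end{theorem}

\begin{proof}
Since $q\notin\F$, the convex core $N(q)$ is homeomorphic to $M$. By removing two nested collars of its boundary, we obtain smooth compact submanifolds $M_0\subset M_1$ of its interior such that the closure $A$ of $M_1-M_0$ is $\partial M\times[0,1]$. Fix a smooth function $\chi$ on $M_1$ which is $0$ near $M_0$ and $1$ near $\partial M_1$.

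Take rational points $q_n\to q$ and vectors $v_n\in T_{q_n}\D$ with $v_n\to v$. Near $q$, we represent the points of $\D$ by a smooth family of metrics on a compact neighborhood of $N(q)$, and their bundles $\E$ by a smooth family of flat connections on one bundle. Let $d_n$ be the connection of $q_n$. The convex cores vary continuously \cite{KS95}. Hence, for large $n$, the interior of $N(q_n)$ contains $M_1$, and $N(q_n)-M_1$ is a collar. Differentiating the family of connections, we obtain $d_n$-closed forms $\eta_n$ on $M_1$ which represent $v_n$ and converge smoothly to a form $\eta$ representing $v$.

By the continuity of $d_hB_\lambda$, for each $\Sigma$ there exist $w_n\in L_\Sigma(q_n)$ converging to $v|_\Sigma$. The classes $w_n-v_n|_\Sigma$ tend to $0$ in the tangent bundle of the character variety of $\Sigma$, at a non-elementary point. By the same construction as for $\eta_n$, they are represented by $d_n$-closed forms $\zeta_n$ on $A$ which tend smoothly to $0$.

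The form $\eta_n+\chi\zeta_n$ on $M_1$ is closed near $\partial M_1$, where it represents the classes $w_n$. By Lemma \ref{lem:extend}, this form and its mirror image extend to a standard form $\omega_n$ on the double of $N(q_n)$, which is closed outside the two copies of $A$. On $A$ we have $d_n\omega_n=d\chi\wedge\zeta_n$. Therefore
\[
\|d_n\omega_n\|\to0.
\]
We have no bound on $\|\omega_n\|$, but Theorem \ref{thm:fund} does not require one. It gives sections $s_n$ such that
\[
\eta_n+d_ns_n\to0\quad\text{in }L^2(M_0).
\]
The sections $s_n$ are bounded in $L^2(M_0)$. Otherwise, by Rellich's theorem, a subsequence of their normalizations would converge to a nonzero parallel section of $\E$, which is impossible as the holonomy is non-elementary. Hence a subsequence converges weakly in the Sobolev space $H^1(M_0)$ to a section $s$ with $\eta=-ds$. Thus $v=0$.
\end{proof}

\begin{corollary}\label{cor:localdiffeo}
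The map $\m$ is a local $C^1$ diffeomorphism on $\D-\F$.
\end{corollary}

\begin{proof}
If $d\m(v)=0$, then $iv=0$ by Theorems \ref{thm:Bonahon} and \ref{thm:hyprigid}. The spaces $\D$ and $\T(\partial M)$ have the same dimension.
\end{proof}

\section{Deformation along earthquake paths}

In this section, we fix a maximal lamination $\nu$ and regard $\T$ as an open subset of $\Hc(\nu)$. All tangent spaces are then identified with $\Hc(\nu)$, and $\Omega$ is constant. We say that $\lambda\in\ML$ \textit{cuts} $\nu$ if every leaf of $\nu$ transversely crosses a leaf of $\lambda$. Our goal is the following.

\begin{theorem}\label{thm:noconj}
If $\lambda$ cuts $\nu$, then $d_hE_\lambda-\id$ is invertible for every $h\in\T$.
\end{theorem}

\subsection{Hessians of length functions}

For closed geodesics, the next proposition is due to Gendulphe \cite{Gen15}. We need it for laminations, where it does not formally follow from strict convexity.

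\begin{prop}\label{prop:hess}
If $\lambda$ cuts $\nu$, then $\Hess\ell_\lambda$ is positive definite at every $h\in\T$.
\end{prop}

\begin{proof}
Fix $\alpha\in\Hc(\nu)$. For each plaque $P$ and small complex $t$, the representations $\rho_P^{t\alpha}$ are quasi-Fuchsian, and their limit sets define a holomorphic motion of $\partial\HH^2$. Its derivative at $t=0$ is a continuous vector field $V_P$ on $\partial\HH^2$. Since $\varphi_{PQ}^{t\alpha}$ conjugates $\rho_Q^{t\alpha}$ to $\rho_P^{t\alpha}$, the difference $V_P-V_Q$ is the Killing field \eqref{eq:phidot}.

Let $w$ be a unit vector based in a plaque $P$. Moving the endpoints of the geodesic through $w$ with the velocities $V_P$ defines a normal Jacobi field $J$ along it. Let $F(w)$ be the value of $|J|^2+|J'|^2$ at the base point of $w$. Then $F$ descends to a continuous function on $T^1(S-\nu)$, and its extension by zero to $T^1S$ is lower semicontinuous. We claim that
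\begin{equation}\label{eq:hess}
\Hess\ell_\gamma(\alpha,\alpha)\geq\int_\gamma F
\end{equation}
for every closed geodesic $\gamma$ which is not a leaf of $\nu$.

Truncate the product $\varphi^{t\alpha}_{P,\gamma P}$ to finitely many plaques. This replaces $\rho_P^{t\alpha}(\gamma)$ by the holonomy of the annulus $\HH^2/\langle\gamma\rangle$, sheared at constant speeds along finitely many disjoint geodesics which cross its core. The core of the sheared annulus is a union of segments crossing rigid strips. We apply the second variation formula to each segment. The boundary terms cancel in pairs, since the shears are linear in $t$. Hence the second derivative of the length is the sum of the integrals of $|J|^2+|J'|^2$, where $J$ is the normal velocity of the axis relative to the strip. The truncated products converge holomorphically in $t$. So this second derivative converges to $\Hess\ell_\gamma(\alpha,\alpha)$, and the integrand converges to $F$ on each plaque. Fatou's lemma gives \eqref{eq:hess}.

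Approximating $\lambda$ by weighted closed geodesics and using the lower semicontinuity, we obtain $\Hess\ell_\lambda(\alpha,\alpha)\geq\int_\lambda F\geq0$.

Suppose that $\Hess\ell_\lambda(\alpha,\alpha)=0$. Then $F$ vanishes on all vectors tangent to $\lambda$. Let $l$ be a lift of a leaf of $\lambda$ which crosses $\tilde\nu$, normalized to be the geodesic from $0$ to $\infty$ in the upper half-plane. Then $V_P(0)=0$ for every plaque $P$ meeting $l$. The function $\psi(g)=\xi_g(0)$ is smooth and nowhere zero on the geodesics $g$ crossing $l$. For plaques $P$ and $Q$ meeting $l$, evaluation of \eqref{eq:phidot} at $0$ gives
\[
\alpha(P,Q)\,\psi(g_Q^-)=\sum_R\alpha(P,R)\bigl(\psi(g_R^+)-\psi(g_R^-)\bigr).
\]
As long as $P$ and $Q$ meet a fixed compact segment of $l$, it follows that
\[
|\alpha(P,Q)|\leq C\sum_R|\alpha(P,R)|\operatorname{length}(l\cap R),
\]
where the sum over the plaques between $P$ and $Q$ converges by (II). By Gronwall's inequality, $\alpha(P,Q)=0$. Thus $\alpha$ vanishes on all transverse arcs contained in leaves of $\lambda$.

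Since $\lambda$ cuts $\nu$, each point of $\nu$ on a transverse arc has a neighborhood in this arc which can be slid along $\nu$ into a leaf of $\lambda$. By compactness and finite additivity, $\alpha=0$.
\end{proof}

\subsection{A constant Lagrangian subspace}

The next proposition is the key to parts (2) and (3) of the Main Theorem.

\begin{prop}\label{prop:squares}
Let $a=a_1\cup\dots\cup a_{3g-3}$ be a pants decomposition containing no leaf of $\nu$. There exists a linear map $x\mapsto v_x$ from $\R^{3g-3}$ to $\Hc(\nu)$, with isotropic image, such that
\[
\sum_jx_j\,d_h\ell_{a_j}(v_x)>0\qquad\text{for all }x\neq0\text{ and all }h\in\T.
\]
\end{prop}

\begin{proof}
Realize $a$ and $\nu$ geodesically in $h$. A \textit{corner} is a plaque of $S-\nu$ together with one of its ideal vertices, and a \textit{gap} is a component of $a-\nu$. Each gap joins two sides of a plaque, and so it cuts off one corner. For a gap $d\subset a_j$, set $x(d)=x_j$.

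Fix a corner, and lift it to the upper half-plane so that its vertex is $\infty$ and its sides are $\{\operatorname{Re}z=0\}$ and $\{\operatorname{Re}z=1\}$. The gaps cutting off this corner lie on nested semicircles of radius greater than $1/2$. Distinct lifts of the curves $a_j$ are at distance at least some $c>0$, and the distance between two nested semicircles is at most the logarithm of the ratio of their radii. Hence these gaps form a finite or infinite sequence $d_1,d_2,\dots$ whose radii satisfy $R_{k+1}\geq e^cR_k$. We set
\[
u(d_k)=\frac1{R_k},\qquad y_k=x(d_1)+\dots+x(d_k),\qquad y(d_k)=\frac{y_{k-1}+y_k}2,
\]
with $y_0=0$. Orient the curves $a_j$, and set $\epsilon(d)=1$ or $-1$ according to whether the corner cut off by $d$ lies on its left or on its right.

Let $\theta_d^-$ and $\theta_d^+$ be the angles in \eqref{eq:cos} at the initial and terminal points of $d$. On a semicircle with center $b$ and radius $R$, the cosine of the angle with the left-pointing vertical direction is $(b-\operatorname{Re}z)/R$, for both orientations. Therefore
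\begin{equation}\label{eq:jump}
\cos\theta_d^--\cos\theta_d^+=\epsilon(d)u(d).
\end{equation}

We now define $v_x$ by using (III). In each plaque $P$, choose $c_P$ outside all the regions cut off by the gaps. In these regions, choose the line field tangent to the geodesics issuing from the vertex. Then the line field is transverse to $a$. Let $\hat a_j$ be the preimage of $a_j$ in $\widehat S$, oriented so that the oriented line field points to its left. The deck involution reverses this orientation, so there is a unique $v_x\in\Hc(\nu)$ with
\[
[v_x]=\sum_jx_j[\hat a_j].
\]
The curves $\hat a_j$ are simple and disjoint. Hence the vectors $v_x$ form an isotropic subspace.

Let $d$ and $d'$ be gaps which occur in this order on a lift of $a_j$, and which lie in plaques $P$ and $Q$. Consider the path which goes from $c_P$ to $d$, follows the lift slightly to its left, and then goes from $d'$ to $c_Q$. Its first part crosses the gaps preceding $d$ in its corner, with the sign $-\epsilon(d)$. It also crosses $d$ itself, with the same sign, exactly when $\epsilon(d)=1$. So this part contributes $-\epsilon(d)y(d)-x_j/2$ to the intersection number with $[v_x]$. The middle part does not meet $a$, and the last part contributes $\epsilon(d')y(d')+x_j/2$. By (III),
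\begin{equation}\label{eq:vx}
v_x(P,Q)=\epsilon(d')y(d')-\epsilon(d)y(d).
\end{equation}
The construction of $v_x$ and the formula \eqref{eq:vx} are topological, and do not depend on $h$.

We substitute \eqref{eq:vx} into \eqref{eq:cos} for $\gamma=a_j$. The last term of \eqref{eq:cos} vanishes by periodicity. The sum of $\cos\theta_d^--\cos\theta_d^+$ over all gaps of $a_j$ is zero, because $\cos\theta$ is a Lipschitz function on the null set $a_j\cap\nu$. Hence the second term of \eqref{eq:vx} contributes nothing, and \eqref{eq:jump} gives
\[
d\ell_{a_j}(v_x)=\sum_{d\subset a_j}y(d)u(d).
\]
This series converges absolutely, since there are finitely many corners, $y_k$ grows at most linearly and $R_k$ grows at least exponentially. We multiply by $x_j$, sum over $j$, and group the gaps by corners. As $x(d_k)=y_k-y_{k-1}$, summation by parts yields
\begin{align*}
\sum_jx_j\,d\ell_{a_j}(v_x)&=\frac12\sum_{\text{corners}}\sum_k\frac{y_k^2-y_{k-1}^2}{R_k}\\
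&=\frac12\sum_{\text{corners}}\sum_ky_k^2\Bigl(\frac1{R_k}-\frac1{R_{k+1}}\Bigr),
\end{align*}
where $1/R_{k+1}=0$ if $d_k$ is the last gap of its corner. This is positive unless all $y_k$ vanish. Every $a_j$ contains a gap, so this happens only for $x=0$.
\end{proof}

\begin{corollary}\label{cor:lagr}
Under the assumption of Proposition \ref{prop:squares}, there exists a Lagrangian subspace $V\subset\Hc(\nu)$ which is transverse, for every $h\in\T$, to the Lagrangian subspace $\mathcal K(h)=\bigcap_j\ker d_h\ell_{a_j}$.
\end{corollary}

\begin{proof}
For $x\neq0$ we have $v_x\notin\mathcal K(h)$. So the isotropic subspace $V=\{v_x\}$ has dimension $3g-3$ and meets $\mathcal K(h)$ trivially.
\end{proof}

\subsection{Absence of conjugate points}

We use an elementary lemma from the Sturm theory of Lagrangian subspaces (compare \cite{Arn85}). A $C^1$ path $\{\Lambda_t\}_{t\in\R}$ of Lagrangian subspaces for a symplectic form $\Omega'$ is \textit{positive} if $\Omega'(\dot w,w)>0$ for every nowhere zero $C^1$ path $w(t)\in\Lambda_t$.

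\begin{lemma}\label{lem:sturm}
Let $\Lambda_t$ be a positive path which is the locally uniform limit of continuous paths $\Lambda_t^n$ of Lagrangian subspaces. Suppose that for each $n$ there is a Lagrangian subspace $\Pi_n$ transverse to $\Lambda^n_t$ for all $t\in\R$. Then $\Lambda_0\cap\Lambda_1=0$.
\end{lemma}

\begin{proof}
Given a Lagrangian splitting $\Pi'\oplus\Pi''$, a Lagrangian subspace transverse to $\Pi''$ is the graph of a map $A\colon\Pi'\to\Pi''$, and is described by the quadratic form $\Omega'(Ay,y)$. Two such subspaces are transverse if and only if the difference of their forms is nondegenerate. Along a positive path, the derivative of the form is positive definite.

We may assume that $\Pi_n\to\Pi$. Suppose that $\Lambda_{t_0}\cap\Pi\neq0$. Take a chart as above containing $\Lambda_{t_0}$ and $\Pi$, and let $Q_t$ be the difference of the forms of $\Lambda_t$ and $\Pi$. It is strictly increasing and degenerate at $t_0$. So for small $\varepsilon>0$, the forms $Q_{t_0\pm\varepsilon}$ are nondegenerate and have different indices. The same holds for $\Lambda^n_t$ and $\Pi_n$ when $n$ is large. Then $\Lambda_t^n\cap\Pi_n\neq0$ for some $t$, which is a contradiction.

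Thus the whole path $\Lambda_t$ lies in the chart with $\Pi''=\Pi$. In this chart, the difference of the forms of $\Lambda_1$ and $\Lambda_0$ is positive definite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:noconj}]
Set $\Phi_t=d_hE_{t\lambda}$. Its graph $\Lambda_t$ is Lagrangian for the form $\Omega'=(-\Omega)\oplus\Omega$ on $\Hc(\nu)\oplus\Hc(\nu)$. For a path $w=(y,\Phi_ty)$ in $\Lambda_t$, we have
\[
\Omega'(\dot w,w)=\Omega(\dot\Phi_ty,\Phi_ty)=\Hess\ell_\lambda(\Phi_ty,\Phi_ty),
\]
since $\Omega$ is constant. Hence $\Lambda_t$ is positive by Proposition \ref{prop:hess}.

Take weighted simple closed curves $\lambda_n\to\lambda$, and let $\Lambda^n_t$ be the graph of $d_hE_{t\lambda_n}$. These paths converge locally uniformly to $\Lambda_t$. For large $n$, the curve $\lambda_n$ crosses each of the finitely many closed leaves of $\nu$. So it belongs to a pants decomposition containing no leaf of $\nu$. Let $V_n$ and $\mathcal K_n$ be given by Corollary \ref{cor:lagr}. The flow $E_{t\lambda_n}$ preserves the lengths of the pants curves, so $d_hE_{t\lambda_n}$ maps $\mathcal K_n(h)$ onto $\mathcal K_n(E_{t\lambda_n}(h))$, which is transverse to $V_n$. This means that $\Lambda^n_t$ is transverse to $\Pi_n=\mathcal K_n(h)\oplus V_n$ for all $t$.

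By Lemma \ref{lem:sturm}, the graphs of $\Phi_0=\id$ and $\Phi_1=d_hE_\lambda$ meet only at $0$.
\end{proof}

The following consequence does not refer to any coordinates.

\begin{corollary}\label{cor:nondeg}
If $(\lambda,\mu)$ fills and $h$ is a fixed point of $E_\mu\circ E_\lambda$, then $1$ is not an eigenvalue of $d_h(E_\mu\circ E_\lambda)$.
\end{corollary}

\begin{proof}
Choose $\nu$ containing the support of $\mu$. The closure of a leaf of $\nu$ contains the support of some nonzero $\kappa\in\ML$. As $i(\mu,\kappa)=0$, we have $i(\lambda,\kappa)>0$, and so the leaf crosses $\lambda$. Hence $\lambda$ cuts $\nu$. By (I), we have $d_h(E_\mu\circ E_\lambda)=d_hE_\lambda$ in the shear coordinates, and Theorem \ref{thm:noconj} applies.
\end{proof}

\section{The identification of the deformation spaces}

\subsection{Local homeomorphisms}

For $m\in\T$, define a homeomorphism $I_m$ of $\T$ by
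\[
I_m(E_{-\lambda}(m))=E_\lambda(m)\qquad(\lambda\in\ML).
\]
Although its definition passes through $\ML$, this map is differentiable away from $m$. The argument follows the idea of \cite{Bon98}.

\begin{lemma}\label{lem:C1}
Let $h=E_{-\lambda}(m)$ with $\lambda\neq0$. Then $I_m$ is differentiable at $h$, and $d_hI_m=-d_hE_{2\lambda}$. In particular, $d_hI_m$ is continuous in $(m,h)$ for $h\neq m$.
\end{lemma}

\begin{proof}
Let $h_n=E_{-\lambda_n}(m)$ converge to $h$, with $h_n\neq h$. Then $\lambda_n\to\lambda$. It is enough to verify the first order expansion along a subsequence, so we take $\nu$, $\varepsilon_n$ and $\alpha$ as in Theorem \ref{thm:tangent}. We work in the shear coordinates for $\nu$, in which $X_\lambda$ is constant. Set $c(t)=E_{t\lambda}(m)$ for $|t|\leq1$. We claim that
\begin{equation}\label{eq:Xn}
\frac{X_{\lambda_n}(c(t))-X_\lambda}{\varepsilon_n}\to\alpha
\end{equation}
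for each $t$, and that the left-hand side is uniformly bounded.

There are finitely many closed geodesics $\gamma$, none of which is a leaf of $\nu$, whose length differentials span the cotangent spaces along $c$. Fix one of them. By Kerckhoff's cosine formula and \eqref{eq:cos}, the values of $d_{c(t)}\ell_\gamma$ on $X_{\lambda_n}$, $X_\lambda$ and $\alpha$ are $\lambda_n(\phi_t)$, $\lambda(\phi_t)$ and $\alpha(\phi_t)$. Here $\phi_t$ is the cosine of the angle with the axis of $\gamma$ in the metric $c(t)$, multiplied by a cutoff function on the axis whose $\gamma$-translates sum to $1$. For large $n$, the leaves of $\lambda_n$ and $\nu$ cross $\gamma$ at angles bounded away from $0$ and $\pi$. Hence we can modify the functions $\phi_t$ so that they have a common compact support and are bounded in one H\"older space. The claim follows from Theorem \ref{thm:tangent} and the uniform boundedness principle.

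The derivative of $X_{\lambda_n}$ tends to $0$ uniformly near $c$. Therefore \eqref{eq:Xn}, dominated convergence and Gronwall's inequality give
\[
E_{t\lambda_n}(m)=c(t)+t\varepsilon_n\alpha+o(\varepsilon_n).
\]
Taking $t=\pm1$ and using $\alpha\neq0$, we obtain $I_m(h_n)-I_m(h)=-(h_n-h)+o(|h_n-h|)$. This proves the lemma, since $d_hE_{2\lambda}=\id$ in these coordinates.
\end{proof}

\begin{prop}\label{prop:local}
The maps $(h,h')\mapsto(\lambda_+,\lambda_-)$ and $(h,h')\mapsto(m_+,m_-)$ are local homeomorphisms on $(\T\times\T)-\Delta$.
\end{prop}

\begin{proof}
A pair $(h,h')$ is mapped to $(\lambda_+,\lambda_-)$ if and only if $h$ is a fixed point of $E_{2\lambda_-}\circ E_{2\lambda_+}$ and $h'=E_{2\lambda_+}(h)$. It is mapped to $(m_+,m_-)$ if and only if $h$ is a fixed point of $I_{m_-}\circ I_{m_+}$ and $h'=I_{m_+}(h)$.

Suppose that $h\neq h'$. By Lemma \ref{lem:C1}, both compositions are $C^1$ near $h$, and they depend continuously on their parameters in the $C^1$ topology. Moreover,
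\[
d_h(I_{m_-}\circ I_{m_+})=d_h(E_{2\lambda_-}\circ E_{2\lambda_+}).
\]
Since $(\lambda_+,\lambda_-)$ fills, this linear map does not have the eigenvalue $1$, by Corollary \ref{cor:nondeg}. We apply the implicit function theorem with a continuous parameter. For all nearby parameters there is a unique fixed point near $h$, and it varies continuously. This gives the continuous local inverses.
\end{proof}

\subsection{The global homeomorphisms}

The next lemma takes care of the Fuchsian loci.

\begin{lemma}\label{lem:top}
Let $A$ and $B$ be manifolds diffeomorphic to $\R^d$, and let $f\colon A\to B$ be a proper continuous map. Let $F\subset A$ be a closed set which is a countable union of submanifolds of codimension at least $3$, on each of which $f$ is smooth and injective. If $f$ is a local homeomorphism on $A-F$, then $f$ is a homeomorphism.
\end{lemma}

\begin{proof}
The set $f(F)$ is closed. By general position, $B'=B-f(F)$ is dense and simply connected, and its intersection with any connected open set is connected. Likewise $A-F$ is dense and connected. Since $f$ is a local homeomorphism on $A-F$, the set $A'=f^{-1}(B')$ is also dense and connected. The proper local homeomorphism $A'\to B'$ is a covering, and hence a homeomorphism. By properness, $f$ is surjective.

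The fiber over $y\in B$ is the intersection of the closures of $f^{-1}(U\cap B')$, where $U$ runs over a nested sequence of balls shrinking to $y$. These closures are compact and connected, so the fiber is connected. It is also countable, since it is discrete outside $F$ and meets each of the submanifolds at most once. Hence it is a point. A proper continuous bijection between manifolds is a homeomorphism.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
We first prove (1). By Section \ref{sec:cores} and Corollary \ref{cor:localdiffeo}, the map $\m$ satisfies the assumptions of Lemma \ref{lem:top} with $F=\F$. Hence it is a homeomorphism, and it is a $C^1$ diffeomorphism from $\D-\F$ onto its image.

We next prove (2). By Theorem \ref{thm:AdSproper} and Proposition \ref{prop:local}, the map $(\T\times\T)-\Delta\to\Fill$ is a proper local homeomorphism with connected domain. By \cite{GM91}, the horizontal and vertical foliations identify $\Fill$ with the bundle of nonzero holomorphic quadratic differentials over $\T$. This bundle is homotopy equivalent to the sphere of dimension $6g-7\geq5$, so it is simply connected. Therefore the map is a homeomorphism. The fixed points of $E_\mu\circ E_\lambda$ correspond bijectively to the preimages of $(\lambda/2,\mu/2)$, so there is exactly one.

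We finally prove (3). The map $(h,h')\mapsto(m_+,m_-)$ is proper by Theorem \ref{thm:AdSproper}, and it is a local homeomorphism outside $\Delta$ by Proposition \ref{prop:local}. It is the identity on $\Delta$, which has codimension $6g-6\geq6$. Lemma \ref{lem:top} with $F=\Delta$ completes the proof.
\end{proof}

\end{document}
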